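\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Prob}{Problem}
\newtheorem{Ques}{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\id}{\mathrm{id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{Kadison's problem for hyperfinite subfactors:\\ smoothing in crossed products by locally compact groups}
\author{Claude}
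\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a non-discrete locally compact group $G$ act strictly outerly on the hyperfinite $\II_1$ factor $M$. We construct a subfactor of $M\vt R$ which is irreducible in $(M\vt R)\rtimes G$ but contains no maximal abelian subalgebra of this crossed product. As a corollary, Kadison's problem on maximal abelian subalgebras has a negative answer even for inclusions of hyperfinite factors, and the converse of Popa's theorem on ergodic embeddings is false.
\end{abstract}

\section{Introduction and results}

Given an inclusion of factors $P\subset N$, we can look inside $P$ for an abelian von Neumann subalgebra $A$ which is maximal abelian in $N$. If there is one, then $P'\cap N\subset A\subset P$, so the inclusion is \emph{irreducible}: $P'\cap N=\cc$. In 1967, Kadison asked for the converse. Throughout this article, von Neumann algebras have separable predual and groups are second countable.

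\begin{Prob}[Kadison]\label{prob}
Let $P\subset N$ be an irreducible inclusion of factors. Does $P$ contain a maximal abelian subalgebra of $N$?
\end{Prob}

Most of the work on this problem assumes that there is a faithful normal conditional expectation from $N$ onto $P$.
\begin{itemize}
\item When $P$ is semifinite, Popa gave a positive answer \cite{Po81}. This covers all inclusions of $\II_1$ factors.
\item When $P$ is of type $\III$, Marrakchi related the problem to Connes' bicentralizer problem \cite{Ma25}. For the recent advances on both, see \cite{Ma26,HM26,Zh26}.
\end{itemize}
Without an expectation, much less is known.
\begin{itemize}
\item Ge and Popa found counterexamples using free entropy \cite{GP98}. Their subfactor $P$ is a free group factor, so it is not amenable.
\item Popa then proved the following necessary condition, which these counterexamples fail.
\end{itemize}

\begin{The}[{\cite{Po21}}]\label{the:popa}
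Let $P\subset N$ be an inclusion of factors, with $P$ not of type $\mathrm I$. If $P$ contains a maximal abelian subalgebra of $N$, then $P$ contains a hyperfinite $\II_1$ factor which is irreducible in $N$.
\end{The}

The converse of Theorem~\ref{the:popa} is equivalent to a positive answer to the hyperfinite case of Problem~\ref{prob}.

\begin{Ques}\label{ques}
Let $P\subset N$ be an irreducible inclusion, where $P$ is the hyperfinite $\II_1$ factor. Does $P$ contain a maximal abelian subalgebra of $N$?
\end{Ques}

To our knowledge this question was open, even for $N$ hyperfinite. We answer it negatively, with examples that live in crossed products. Recall that a continuous action $\alpha:G\acts M$ on a factor is \emph{strictly outer} if $M'\cap(M\rtimes G)=\cc$. We write $R$ for a copy of the hyperfinite $\II_1$ factor on which $G$ acts trivially.

\begin{mainthm}\label{thmA}
Let $\alpha:G\acts M$ be a strictly outer action of a non-discrete locally compact group on the hyperfinite $\II_1$ factor. Let $G$ act on $\M=M\vt R$ by $\alpha\otimes\id$. There is a hyperfinite $\II_1$ subfactor $P\subset\M$ such that
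\[P'\cap(\M\rtimes G)=\cc\qquad\text{and}\qquad A'\cap(\M\rtimes G)\not\subset\M\]
for every abelian von Neumann subalgebra $A\subset P$.
\end{mainthm}

For discrete $G$ the crossed product is a $\II_1$ factor, so by \cite{Po81} no such $P$ exists. Choosing $G$ amenable and non-discrete gives the following.

\begin{maincor}\label{corB}
Let $N$ be the hyperfinite factor of type $\II_\infty$, or of type $\III_\lambda$ with $0<\lambda\leq1$. Then $N$ has an irreducible hyperfinite $\II_1$ subfactor which contains no maximal abelian subalgebra of $N$.
\end{maincor}

For $f\in L^1(G)$, consider the \emph{smoothing map}
\[S_f(x)=\int_Gf(g)\,\alpha_{g^{-1}}(x)\,d\mu(g),\]
where $\mu$ is a left Haar measure. Theorem~\ref{thmA} rests on the following \emph{uniform smoothing} result.

\begin{mainthm}\label{thmC}
In the setting of Theorem~\ref{thmA}, let $f\in L^1(G)$ and $\varepsilon>0$. There is a hyperfinite $\II_1$ subfactor $P\subset\M$ such that $P'\cap(\M\rtimes G)=\cc$ and
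\[\forall x\in P,\qquad\norm{S_f(x-\tau(x)1)}_2\leq\varepsilon\norm{x}_1.\]
\end{mainthm}

The meaning of this estimate is clearest in its dual form. Take $f=1_X/\mu(X)$ and put $\alpha_X(y)=\mu(X)^{-1}\int_X\alpha_g(y)\,d\mu(g)$. Then every state $\psi$ on $P$, however singular, satisfies
\[\forall y\in\M,\qquad|\psi(E_P(\alpha_X(y)))-\tau(y)|\leq\varepsilon\norm{y}_2,\]
where $E_P$ is the trace preserving conditional expectation. So one smoothing makes all the states of $P$ normal at once.

Morando's work on strictly outer actions \cite{Mo24} locates $M'\cap(M\rtimes G)$ by showing that functions on $G$ are central in the algebra of intertwiners of the bimodule of the action. The decisive step is to smooth a singular state along the group, which makes its marginals normal while keeping its correlations. Our maps $S_f$ resemble this smoothing, and we borrow the formulation in terms of intertwiners. We build a subfactor on which smoothing flattens every state, while enough correlations survive to keep it irreducible. The flattening then prevents $L^\infty(G)$ from being central among the intertwiners of any abelian subalgebra (Lemma~\ref{lem:obstruction}).

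The construction of $P$ by successive matrix algebras follows Popa's iterative method \cite{Po81,Po21}. The finite dimensional step, Lemma~\ref{lem:step}, is inspired by approximate randomization and locking in quantum information theory \cite{HLSW,DHLST}. It uses the mutually unbiased bases of \cite{WF89}.

\section{Preliminaries}

\paragraph*{Matrix subfactors.}
The trace of a finite factor is denoted by $\tau$, and $\norm{x}_p=\tau(|x|^p)^{1/p}$. The trace preserving conditional expectation $E_F$ onto a subalgebra $F$ is contractive for $\norm\cdot_1$ and $\norm\cdot_2$. A \emph{matrix subfactor} is a unital finite dimensional subfactor. For $x=(x_{ij})\in M_n(\cc)$, the Hilbert--Schmidt norm is at most the trace norm, so that
\begin{equation}\label{eq:HS}
\Big(\sum_{i,j}|x_{ij}|^2\Big)^{1/2}\leq n\norm{x}_1\qquad\text{and}\qquad\norm{x}_2\leq\sqrt n\,\norm{x}_1.
\end{equation}
The $r^2$ products of powers of the clock and shift matrices form a \emph{Weyl system} $(u_s)$ of $D\cong M_r(\cc)$. It is an orthonormal basis of $L^2(D)$ made of unitaries. If $y$ belongs to an algebra containing $D$ unitally, then $\sum_su_s^*yu_s$ commutes with $D$.

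If $B$ is a matrix subfactor of the hyperfinite $\II_1$ factor $M$, then $M=B\otimes(B'\cap M)$ and $B'\cap M$ is again the hyperfinite $\II_1$ factor. For every $m$, the factor $B'\cap M$ is thus generated by an increasing sequence of matrix subfactors whose sizes are multiples of $m$.

\paragraph*{Crossed products.}
We refer to \cite[Chapter X, \S1]{Ta03} for details. Let $\alpha:G\acts M$ be a continuous action. Define $\pi:M\to M\vt L^\infty(G)$ by $\pi(x)(g)=\alpha_{g^{-1}}(x)$. The crossed product $M\rtimes G\subset M\vt B(L^2G)$ is generated by $\pi(M)$, which we identify with $M$, and by the unitaries $1\otimes\lambda_g$. It is the fixed point algebra of the action $\gamma=\alpha\otimes\operatorname{Ad}\rho$, where $\rho$ is the right regular representation \cite[X.1.22]{Ta03}.

If $G$ acts trivially on $T$, then $(M\vt T)\rtimes G=(M\rtimes G)\vt T$. A strictly outer action is outer: $\alpha_g$ is not inner for $g\neq1$.

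We need the following part of Landstad's duality theorem.

\begin{Prop}[{\cite[Theorem II.2.2]{NT79}, see also \cite[Proposition 1.22]{VV03}}]\label{prop:landstad}
Let $\gamma:G\acts Z$ be a continuous action on a von Neumann algebra. Assume that $Z$ contains unitally a copy of $L^\infty(G)$ on which $\gamma$ acts by translation. Then $Z$ is generated by $Z^\gamma$ and this copy of $L^\infty(G)$.
\end{Prop}

For the circle group, which suffices for the $\II_\infty$ case of Corollary~\ref{corB}, this is elementary: each Fourier coefficient of an element of $Z$ is the product of a character and a fixed element.

\paragraph*{Smoothing maps.}
Let $M$ be a $\II_1$ factor. The map $S_f$ has norm at most $\norm{f}_{1}$ on $L^2(M)$, and $S_f(1)=\int f\,d\mu$. The smoothing maps are the matrix coefficients of $\pi$: for $\xi,\eta\in L^2(G)$,
\begin{equation}\label{eq:coeff}
(\id\otimes\omega_{\xi,\eta})(\pi(x))=S_{\xi\overline\eta}(x),\qquad\text{where }\omega_{\xi,\eta}=\langle\,\cdot\,\xi,\eta\rangle.
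\end{equation}

\paragraph*{The Powers--St{\o}rmer inequality.}
Let $\operatorname{Tr}$ be a faithful normal semifinite trace. For positive integrable $\sigma,\sigma'$ we have $\norm{\sigma-\sigma'}_1\geq\norm{\sigma^{1/2}-\sigma'^{1/2}}_2^2$ \cite[IX.1.2]{Ta03}. Take $\sigma=aa^*$ and $\sigma'=bb^*$ with $a,b$ square integrable. By polar decomposition, $\sigma^{1/2}=av^*$ and $\sigma'^{1/2}=wb^*$ for some partial isometries $v,w$. Hence
\begin{equation}\label{eq:PS}
\norm{aa^*-bb^*}_1\geq\norm{a}_2^2+\norm{b}_2^2-2\norm{b^*a}_1.
\end{equation}

\paragraph*{Averaging over matrix subfactors.}
The next two lemmas are standard consequences of hyperfiniteness.

\begin{Lem}\label{lem:irr}
Let $M\subset N$ be irreducible, with $M$ the hyperfinite $\II_1$ factor. Let $F\subset M$ be a matrix subfactor, $\delta>0$, and $\Omega$ a finite set of normal functionals on $N$ vanishing at $1$. There is a matrix subfactor $D\subset F'\cap M$ such that each $\omega\in\Omega$ has norm at most $\delta$ on $(F\vee D)'\cap N$.
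\end{Lem}

\begin{proof}
Let $(D_\nu)$ be an increasing sequence of matrix subfactors generating $F'\cap M$. If no $D_\nu$ works, there are $\omega\in\Omega$ and, for infinitely many $\nu$, contractions $y_\nu\in(F\vee D_\nu)'\cap N$ with $|\omega(y_\nu)|>\delta$. A weak-$*$ cluster point $y$ lies in $M'\cap N=\cc$ and satisfies $|\omega(y)|\geq\delta$. This contradicts $\omega(1)=0$.
\end{proof}

\begin{Lem}\label{lem:outer}
Let $\theta$ be an outer automorphism of the hyperfinite $\II_1$ factor $M$, and $B\subset M$ a matrix subfactor. Let $(Q_\nu)$ be an increasing sequence of matrix subfactors generating $Q=B'\cap M$. Then
\[\Big\lVert\int_{\U(Q_\nu)}u\,\theta(u)^*\,du\Big\rVert_2\longrightarrow0.\]
\end{Lem}

\begin{proof}
The integral is the orthogonal projection of $1$ onto the space of $\zeta\in L^2(M)$ such that $x\zeta=\zeta\theta(x)$ for all $x\in Q_\nu$. These spaces decrease, so it suffices to show that their intersection is zero.

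Assume that $x\zeta=\zeta\theta(x)$ for all $x\in Q$. Let $(e_{ij})$ be matrix units of $B$, and put $\zeta_{ab}=\sum_je_{ja}\zeta\theta(e_{bj})$. The relation $x\zeta_{ab}=\zeta_{ab}\theta(x)$ holds for $x\in Q$ and for $x\in B$, hence for all $x\in M$. If $\zeta_{ab}$ were nonzero, its polar part would be a unitary implementing $\theta$ or $\theta^{-1}$. So $\zeta_{ab}=0$, and $\zeta=\sum_{a,b}e_{a1}\zeta_{ab}\theta(e_{1b})=0$.
\end{proof}

\section{Proof of the theorems}

We begin by finding partitions of unity whose projections look like scalars after smoothing. This is where the non-discreteness of $G$ is used.

\begin{Lem}\label{lem:partition}
Let $\alpha:G\acts M$ be an outer action of a non-discrete locally compact group on the hyperfinite $\II_1$ factor. Let $B\subset M$ be a matrix subfactor, $\mathcal S\subset B$ a finite set, $f\in L^1(G)$, $m\geq2$ and $\delta>0$. There are projections $q_1,\dots,q_m\in B'\cap M$ with sum $1$ such that
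\[\sum_{b\in\mathcal S}\sum_{c=1}^m\big\lVert S_f\big(b(q_c-\tfrac1m)\big)\big\rVert_2\leq\delta.\]
\end{Lem}

\begin{proof}
Choose $(Q_\nu)$ as in Lemma~\ref{lem:outer}, with sizes $d_\nu$ divisible by $m$. Fix $b\in\mathcal S$. Expanding the square, we get
\[\int_{\U(Q_\nu)}\norm{S_f(bu)}_2^2\,du\leq\norm{b}^2\iint|f(g)||f(h)|\,\Big\lVert\int_{\U(Q_\nu)}u\,\alpha_{gh^{-1}}(u)^*\,du\Big\rVert_2\,d\mu(g)\,d\mu(h).\]
The last norm is at most $1$, and it tends to $0$ for $g\neq h$ by Lemma~\ref{lem:outer}. Since $G$ is not discrete, the diagonal of $G\times G$ is negligible. By dominated convergence, the left hand side tends to $0$.

Define $L:L^2(Q_\nu)\to L^2(M)$ by $L(x)=S_f(bx)$, and write $d=d_\nu$. By Schur orthogonality, $\int\norm{L(u)}_2^2\,du=\norm{L}_{\mathrm{HS}}^2/d^2$. The group $\U(Q_\nu)$ also acts irreducibly by conjugation on the elements of trace zero, a space of dimension $d^2-1$. So for $y\in Q_\nu$ with $\tau(y)=0$ and $\norm{y}_2\leq1$,
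\[\int\norm{L(uyu^*)}_2^2\,du\leq\frac{\norm{L}_{\mathrm{HS}}^2}{d^2-1}\leq2\int\norm{S_f(bu)}_2^2\,du.\]
Take a partition of unity $(q^0_c)$ in $Q_\nu$ made of $m$ projections of trace $1/m$. Apply this bound to $y=q^0_c-1/m$, and sum over $b$ and $c$. For $\nu$ large, some $u\in\U(Q_\nu)$ makes the projections $q_c=uq_c^0u^*$ suitable.
\end{proof}

The next lemma is the inductive step. It replaces a matrix subfactor $D$ by a matrix subfactor $K$ which is as good as $D$ for cutting down the relative commutant, but which smoothing almost reduces to the scalars.

\begin{Lem}\label{lem:step}
Let $\alpha:G\acts M$ be as in Lemma~\ref{lem:partition} and put $N=M\rtimes G$. Let $F,D\subset M$ be commuting matrix subfactors, $f\in L^1(G)$ and $\varepsilon>0$. There are a matrix algebra $T\neq\cc$, on which $G$ acts trivially, and a matrix subfactor $K\neq\cc$ of $M\otimes T$ commuting with $F$, such that:
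\begin{enumerate}
\item if $y\in N\otimes T$ commutes with $K$, then $(\id\otimes\tau)(y)$ commutes with $D$;
\item $\norm{S_f(x-E_F(x))}_2\leq\varepsilon\norm{x}_1$ for all $x\in F\vee K$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may assume that $\norm{f}_1\leq1$. Let $(b_\beta)$ be a Weyl system of $F\cong M_d(\cc)$, and $(u_s)_{0\leq s<r^2}$ a Weyl system of $D\cong M_r(\cc)$. Fix an odd prime $t\geq r^2$ such that $d^2t^{-1/2}\leq\varepsilon/2$. Consider the abelian group and the set
\[J=\zz/r^2\zz\times\zz/t\zz,\qquad C=J\times\zz/t\zz,\]
and put $n=|J|$ and $m=|C|=nt$. By Lemma~\ref{lem:partition}, there is a partition of unity $(q_c)_{c\in C}$ in $(F\vee D)'\cap M$ such that
\begin{equation}\label{eq:wild}
\sum_{\beta,s,c}\big\lVert S_f\big(b_\beta u_s(q_c-\tfrac1m)\big)\big\rVert_2\leq\frac{\varepsilon}{2\sqrt n}.
\end{equation}
For $a\in J$ and $h\in\zz/t\zz$, put $p_a=\sum_hq_{(a,h)}$ and $p'_h=\sum_aq_{(a,h)}$.

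\medskip\noindent\emph{Definition of $T$ and $K$.}
For $j=(s,l)\in J$, with $0\leq s<r^2$, write $u_j=u_s$ and
\[\chi_j(h)=\exp\big(2\pi\mathrm i\,(sh^2+lh)/t\big),\qquad w_j=\sum_h\chi_j(h)\,p'_h.\]
The numbers $\kappa_{ij}=t^{-1}\sum_h\overline{\chi_i(h)}\chi_j(h)$ satisfy
\begin{equation}\label{eq:gauss}
\kappa_{ii}=1\qquad\text{and}\qquad|\kappa_{ij}|\leq t^{-1/2}\quad\text{for }i\neq j.
\end{equation}
Indeed, let $i\neq j$. If their first coordinates agree, then $\kappa_{ij}=0$. Otherwise these coordinates differ modulo $t$, and $t\kappa_{ij}$ is a quadratic Gauss sum.

Let $T=B(\ell^2J)\otimes M_3(\cc)^{\otimes J}$. Denote by $E_{ij}$ the matrix units of $B(\ell^2J)$, and put $V_j=\sum_aE_{j+a,a}$. Let $z_j\in M_3(\cc)^{\otimes J}$ be the diagonal matrix of the three cube roots of unity, placed in the $j$-th leg. The unitaries $z_i^*z_j$ with $i\neq j$ are distinct characters of $(\zz/3\zz)^J$, so they are orthonormal. In $M\otimes T$, define
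\[v_j=u_jw_j\otimes V_j^*\otimes z_j,\qquad e=\sum_ap_a\otimes E_{aa}\otimes1,\qquad k_{ij}=v_i^*\,e\,v_j.\]
Then $k_{ij}=\sum_{c}q_c\,\Phi_c(E_{ij})$, where $\Phi_{(a,h)}:B(\ell^2J)\to D\otimes T$ is the unital $*$-homomorphism given by
\[\Phi_{(a,h)}(E_{ij})=\overline{\chi_i(h)}\chi_j(h)\;u_i^*u_j\otimes E_{i+a,j+a}\otimes z_i^*z_j.\]
The projections $q_c$ commute with $D\otimes T$. So the $k_{ij}$ are matrix units, and they span a matrix subfactor $K\cong M_n(\cc)$ which commutes with $F$.

\medskip\noindent\emph{Proof of 1.}
If $y$ commutes with $K$, then
\[y=\sum_jk_{j0}\,y\,k_{0j}=\sum_jv_j^*\,y'\,v_j,\qquad\text{where }y'=ev_0yv_0^*e.\]
Put $y''=(\id\otimes\tau)(y')\in N$. Conjugation by a unitary of $T$ does not affect $\id\otimes\tau$, and the $u_s$ commute with the $w_j$. Therefore
\[(\id\otimes\tau)(y)=\sum_su_s^*\Big(\sum_lw_{(s,l)}^*\,y''\,w_{(s,l)}\Big)u_s.\]
By orthogonality of the characters of $\zz/t\zz$, the inner sum equals $t\sum_hp'_hy''p'_h$. It does not depend on $s$, so $(\id\otimes\tau)(y)$ commutes with $D$.

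\medskip\noindent\emph{Proof of 2.}
First take $x=\sum x_{ij}k_{ij}\in K$, and let $X=\sum x_{ij}E_{ij}$. Put
\[\widetilde x=\frac1m\sum_c\Phi_c(X)=\frac1n\sum_{i,j}x_{ij}\,\kappa_{ij}\;u_i^*u_j\otimes V_{i-j}\otimes z_i^*z_j.\]
The terms with $i=j$ add up to $\tau(x)1$. The other terms are multiples of orthonormal unitaries. By \eqref{eq:gauss} and \eqref{eq:HS},
\begin{equation}\label{eq:flat}
\norm{\widetilde x-\tau(x)1}_2\leq\frac1{n\sqrt t}\Big(\sum_{i\neq j}|x_{ij}|^2\Big)^{1/2}\leq t^{-1/2}\norm{x}_1.
\end{equation}
Next, write $\Phi_c(X)=\sum_su_s\otimes y_{c,s}$ with $y_{c,s}\in T$. We have $\norm{y_{c,s}}_2\leq\norm{\Phi_c(X)}_2=\norm{x}_2\leq\sqrt n\norm{x}_1$, and
\[x-\widetilde x=\sum_{c,s}u_s(q_c-\tfrac1m)\otimes y_{c,s}.\]
Since $G$ acts trivially on $T$, this and \eqref{eq:flat} give, for every $\beta$,
\begin{equation}\label{eq:onebeta}
\norm{S_f(b_\beta(x-\tau(x)1))}_2\leq\Big(t^{-1/2}+\sqrt n\sum_{c,s}\big\lVert S_f\big(b_\beta u_s(q_c-\tfrac1m)\big)\big\rVert_2\Big)\norm{x}_1.
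\end{equation}

Now let $x\in F\vee K\cong F\otimes K$. Then $x=\sum_\beta b_\beta x_\beta$ with $x_\beta=E_K(b_\beta^*x)$, so that $\norm{x_\beta}_1\leq\norm{x}_1$. Moreover $x-E_F(x)=\sum_\beta b_\beta(x_\beta-\tau(x_\beta)1)$. Applying \eqref{eq:onebeta} to each $x_\beta$ and using \eqref{eq:wild}, we obtain
\[\norm{S_f(x-E_F(x))}_2\leq\big(d^2t^{-1/2}+\varepsilon/2\big)\norm{x}_1\leq\varepsilon\norm{x}_1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We construct matrix algebras $T_1,T_2,\dots$ and take $R$ to be their infinite tensor product with respect to the traces. This is legitimate by the uniqueness of the hyperfinite $\II_1$ factor. Put
\[M_k=M\otimes T_1\otimes\dots\otimes T_k,\qquad N_k=M_k\rtimes G=(M\rtimes G)\otimes T_1\otimes\dots\otimes T_k.\]
Each $M_k$ is a hyperfinite $\II_1$ factor on which $G$ acts strictly outerly. We denote by $\mathbb E_j$ the conditional expectation onto $N_j$ obtained by applying the trace to the legs $T_i$ with $i>j$. As soon as $N_j$ is defined, we fix a dense sequence $(\omega_{j,i})_{i\geq0}$ in $\{\omega\in(N_j)_*\mid\omega(1)=0\}$.

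Start with $F_0=\cc$, and assume that $M_k$ and a matrix subfactor $F_k\subset M_k$ are given. By Lemma~\ref{lem:irr}, there is a matrix subfactor $D_k\subset F_k'\cap M_k$ such that
\begin{equation}\label{eq:Dk}
|\omega_{j,i}(\mathbb E_j(y))|\leq2^{-k}\norm{y}\qquad\text{for all }i,j\leq k\text{ and }y\in(F_k\vee D_k)'\cap N_k.
\end{equation}
Apply Lemma~\ref{lem:step} to $F_k,D_k\subset M_k$, with $2^{-k-1}\varepsilon$ in place of $\varepsilon$. This gives $T_{k+1}$ and $K_k\subset M_{k+1}$, and we put $F_{k+1}=F_k\vee K_k$. The sizes of the $F_k$ tend to infinity, so $P=(\bigcup_kF_k)''\subset\M$ is a hyperfinite $\II_1$ factor.

Let $y\in P'\cap(\M\rtimes G)$. For each $k$, the element $\mathbb E_{k+1}(y)$ commutes with $F_k$ and $K_k$. By item~1 of Lemma~\ref{lem:step}, $\mathbb E_k(y)$ commutes with $F_k$ and $D_k$. Then \eqref{eq:Dk} gives $|\omega_{j,i}(\mathbb E_j(y))|\leq2^{-k}\norm{y}$ for all $k\geq\max(i,j)$. So $\mathbb E_j(y)$ is annihilated by every normal functional vanishing at $1$, which means that it is a scalar. Since $\mathbb E_j(y)\to y$ weakly, $y$ is a scalar.

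Finally, let $x\in P$ and put $x_k=E_{F_k}(x)$. Then $x_0=\tau(x)1$, $\norm{x_k}_1\leq\norm{x}_1$ and $\norm{x_k-x}_2\to0$. By item~2 of Lemma~\ref{lem:step},
\[\norm{S_f(x-\tau(x)1)}_2\leq\sum_{k\geq0}\norm{S_f(x_{k+1}-x_k)}_2\leq\sum_{k\geq0}2^{-k-1}\varepsilon\norm{x}_1=\varepsilon\norm{x}_1.\qedhere\]
\end{proof}

It remains to see why uniform smoothing rules out maximal abelian subalgebras. The algebra $Z$ in the next proof consists of the intertwiners of $L^2(\M)\otimes L^2(G)$, viewed as an $A$-$\M$-bimodule. It is shown in \cite{Mo24} that central functions on $G$ confine the relative commutant. We use the converse, which comes from Proposition~\ref{prop:landstad}.

\begin{Lem}\label{lem:obstruction}
Let $G\acts\M$ be a continuous action on a $\II_1$ factor, and $A\subset\M$ an abelian von Neumann subalgebra. Let $\xi,\eta\in L^2(G)$ be unit vectors with $|\xi|=|\eta|$, and put $f=\xi\overline\eta$. Assume that, for some $\varepsilon<1$, we have $\norm{S_f(p)}_1\leq\varepsilon\tau(p)$ for all projections $p\in A$. Then $A'\cap(\M\rtimes G)\not\subset\M$.
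\end{Lem}

\begin{proof}
Endow $\mathcal B=\M\vt B(L^2G)$ with the trace $\mathrm T=\tau\otimes\operatorname{Tr}$. Let $e_\xi,e_\eta\in1\otimes B(L^2G)$ be the rank one projections onto $\xi$ and $\eta$. Consider the normal functional
\[\omega=\mathrm T\big((e_\xi-e_\eta)\,\cdot\,\big)=\tau\otimes(\omega_{\xi,\xi}-\omega_{\eta,\eta}).\]
It vanishes on $\M\vt L^\infty(G)$, because $|\xi|=|\eta|$.

For a projection $p\in A$, put $a=\pi(p)e_\xi$ and $b=\pi(p)e_\eta$. Then $\norm{a}_2^2=\norm{b}_2^2=\tau(p)$. By \eqref{eq:coeff},
\[\norm{b^*a}_1=\norm{e_\eta\pi(p)e_\xi}_1=\norm{S_f(p)}_1\leq\varepsilon\tau(p).\]
So \eqref{eq:PS} gives $\norm{\pi(p)(e_\xi-e_\eta)\pi(p)}_1\geq2(1-\varepsilon)\tau(p)$. Let $z_p$ be the sign of the self-adjoint element $\pi(p)(e_\xi-e_\eta)\pi(p)$. It is a contraction in $\pi(p)\mathcal B\pi(p)$, and $\omega(z_p)\geq2(1-\varepsilon)\tau(p)$.

For a finite partition of unity $\mathcal P$ in $A$, the element $z_{\mathcal P}=\sum_{p\in\mathcal P}z_p$ is a contraction which commutes with $\pi(\mathcal P)$, and $\omega(z_{\mathcal P})\geq2(1-\varepsilon)$. Since $A$ is abelian, these partitions are directed by refinement. Let $z$ be a weak-$*$ cluster point of the net $(z_{\mathcal P})$. It belongs to $Z=\pi(A)'\cap\mathcal B$ and satisfies $\omega(z)>0$. Hence
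\begin{equation}\label{eq:notdiag}
Z\not\subset\M\vt L^\infty(G).
\end{equation}

The action $\gamma=\alpha\otimes\operatorname{Ad}\rho$ fixes $\pi(A)$ pointwise, so it preserves $Z$, and $Z^\gamma=\pi(A)'\cap(\M\rtimes G)$. Moreover $Z$ contains $1\otimes L^\infty(G)$, on which $\gamma$ acts by translation. By Proposition~\ref{prop:landstad}, $Z$ is generated by $Z^\gamma$ and $1\otimes L^\infty(G)$. If $Z^\gamma$ were contained in $\pi(\M)$, then $Z$ would be contained in $\M\vt L^\infty(G)$, contradicting \eqref{eq:notdiag}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose a compact neighborhood $X$ of $1$ and $g\in G$ such that $gX\cap X=\emptyset$. Put
\[\xi=\frac{1_X+1_{gX}}{\sqrt{2\mu(X)}},\qquad\eta=\frac{1_X-1_{gX}}{\sqrt{2\mu(X)}},\qquad f=\xi\overline\eta.\]
These are unit vectors with $|\xi|=|\eta|$, and $S_f(1)=\int f\,d\mu=0$. Let $P$ be given by Theorem~\ref{thmC} for this $f$ and $\varepsilon=1/2$. Then $P'\cap(\M\rtimes G)=\cc$, and every projection $p\in P$ satisfies
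\[\norm{S_f(p)}_1\leq\norm{S_f(p)}_2\leq\tfrac12\tau(p).\]
So Lemma~\ref{lem:obstruction} applies to every abelian von Neumann subalgebra $A\subset P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
Let $G$ be the circle group in the $\II_\infty$ case. Let $G=\rr\rtimes\zz$, where $\zz$ acts by powers of $\lambda$, in the $\III_\lambda$ case with $\lambda<1$. Let $G=\rr\rtimes\rr_+^*$ in the $\III_1$ case. The range of the modular function $\delta_G$ is $\{1\}$, $\lambda^{\zz}$ and $\rr_+^*$ respectively.

Every locally compact group has a strictly outer action on the hyperfinite $\II_1$ factor \cite[Section 5]{Va05}. Fix one for $G$, and put $N=\M\rtimes G$. It is a factor, and it is injective because $G$ is amenable. By Theorem~\ref{thmA}, it has an irreducible hyperfinite $\II_1$ subfactor $P$ such that $A'\cap N\neq A$ for every abelian $A\subset P$. It remains to identify $N$.

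Let $\varphi$ be the dual weight of $\tau$. Its modular group fixes $\M$ and multiplies $1\otimes\lambda_g$ by $\delta_G(g)^{\mathrm it}$ \cite[X.1.17]{Ta03}. For the circle group, $\varphi$ is thus an infinite trace. A type $\mathrm I$ factor has no proper irreducible subfactor, so $N$ is of type $\II_\infty$.

In the other cases, the centralizer of $\varphi$ contains the irreducible subfactor $\M$, so it is a factor. By \cite{Co73}, $S(N)\cap\rr_+^*$ is then the nonzero spectrum of the modular operator of $\varphi$, which is $\delta_G(G)$. So $N$ has the required type. We conclude by the uniqueness of the injective factors of these types \cite{Co76,Ha87}.
\end{proof}

\end{document}
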